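# Noether's Problem for Some Metacyclic Groups: Irrational Linear Quotients

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $p$ and $\ell$ be primes with $\ell\equiv1\pmod p$, and let $V$ be a faithful irreducible complex representation of the non-abelian group $G$ of order $p\ell$. The field $\mathbb C(V)^G$ is retract rational, so its unramified cohomology is trivial, and it is rational if the primes above $\ell$ in $\mathbb Z[\zeta_p]$ are principal. We prove that $\mathbb C(V)^G$ is **not** rational when $p$ is large and $\ell$ lies outside a set of relative density at most $p^{-p/4+o(p)}$. It is not even a rational function field in two variables over a subfield. Thus the linear Noether problem over $\mathbb C$ has a negative answer for metacyclic groups.

## §1. Introduction

Let $G$ be a finite group and $V$ a faithful representation of $G$ over a field $k$. The linear form of Noether's problem asks whether $k(V)^G$ is rational, that is, purely transcendental over $k$. When $V$ is the regular representation, the fixed field is written $k(G)$.

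Over $\mathbb C$ the answer can be negative [Sa2; Bo; Pe]. As far as we know, every published counterexample for a finite group is detected by unramified cohomology. On the positive side, the alternating groups were settled recently [STZ], and there is a long series of results on groups that are close to being cyclic. We recall three of them.

**Theorem 1.1** (Hu and Kang [HK]; Kang [Ka1]). *Let $G$ be a non-abelian $p$-group. Then $k(G)$ is rational in each of the following cases:*

1. *$G$ has order $p^n$ and a cyclic subgroup of index $p$, and $k$ contains a primitive $p^{n-2}$-th root of unity;*
2. *$G$ is metacyclic of exponent $p^e$, and $k$ contains a primitive $p^e$-th root of unity.*

**Theorem 1.2** (Kang [Ka2]). *Suppose that $G$ has an abelian normal subgroup with cyclic quotient of order $n$. If $\mathbb Z[\zeta_n]$ is a unique factorization domain, then $\mathbb C(G)$ is rational.*

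For primes $p,\ell$ with $\ell\equiv 1\pmod p$, let $G_{\ell,p}=C_\ell\rtimes C_p$ be the non-abelian group of order $p\ell$.

**Theorem 1.3** (Chu and Huang [CH]; see also Kang and Zhou [KZ]). *If $\ell$ is the norm of an element of $\mathbb Z[\zeta_p]$, then $\mathbb C(G_{\ell,p})$ is rational.*

The standard way to prove such results is to pass to a small induced representation and to linearize a monomial action of a cyclic group (see also [Ha]). For $G_{\ell,p}$ this breaks down when the primes above $\ell$ are not principal. The same kind of ideal class underlies Swan's counterexample over $\mathbb Q$ [Sw]. Over $\mathbb C$, however, it was not known whether the class is an obstruction or only a defect of the method. Cohomology cannot decide this, because of the following result.

**Theorem 1.4** (Saltman [Sa1; Sa3]). *The field $\mathbb C(G_{\ell,p})$ is retract rational. The same therefore holds for $\mathbb C(V)^{G_{\ell,p}}$, for every faithful $V$.*

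Our main result shows that the ideal class is a real obstruction.

**Theorem 1.5.** *For each prime $p$ there is a set $\mathcal P_p$ of primes $\ell\equiv1\pmod p$, whose density among all such primes is at least $1-p^{-p/4+o(p)}$ as $p\to\infty$, with the following property. If $\ell\in\mathcal P_p$ and $V$ is a faithful irreducible complex representation of $G=G_{\ell,p}$, then $\mathbb C(V)^G$ is not rational over $\mathbb C$. More precisely, it is not purely transcendental of degree $2$ over any subfield containing $\mathbb C$.*

We deduce this from a criterion for monomial actions. Let $\pi=\langle\sigma\rangle$ be cyclic of order $p$. Let $M$ be a non-zero ideal of $\mathbb Z[\zeta_p]$, with $\sigma$ acting as $\zeta_p$, and let $N=\operatorname{Hom}(M,\mathbb Z)$. Put
$$\|m\|_v=\frac1p\sum_{g\in\pi}|\langle gm,v\rangle|,\qquad b(M)=\min\{\|m\|_v:\ 0\ne m\in M,\ 0\ne v\in N\}.$$
The number $b(M)$ depends only on the ideal class of $M$.

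**Theorem 1.6.** *Let $p\ge5$ and $b(M)>512$. Let $y$ be a variable fixed by $\pi$. Then $\mathbb C(M)^\pi(y)$ is not purely transcendental of degree $2$ over any subfield containing $\mathbb C$.*

Theorem 1.5 does not decide the regular representation, where many more variables are adjoined. It does show that, for each $\ell\in\mathcal P_p$, one of two things happens. Either $\mathbb C(G_{\ell,p})$ is retract rational but not stably rational, or $V/G_{\ell,p}$ is stably rational but not rational. We do not know which.

We now outline the proof of Theorem 1.6. The Noether–Fano method (see [Ko], and [CDK] for toric threefolds with a group action) is normally applied to varieties that are not ruled. But $V/G$ is always ruled, so the extra variable $y$ is the main difficulty.

We argue by descent, alternating between two structures on $\mathbb C(M)(y)$. One is a fibration in lines over a torus, and the other is a torus action with a one-dimensional quotient. Each passage from one to the other rests on the fact that a Laurent polynomial with a very small Newton polytope is a monomial. After two passages, the degree of a fixed linear system on the lines has dropped.

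Several ingredients are adapted from elsewhere. Lemma 2.3 is an instance of the principle that $F$-purity implies log canonicity [HW], and is close in spirit to [AI]. Section 3 borrows from Sarkisov's treatment of conic bundles [Sar], and from the use of isogenies in generic vanishing theory [CJ]. The local functions in Section 4 come from the theory of polyhedral divisors [AH].

Section 2 contains the preliminary lemmas. Sections 3 and 4 carry out the two halves of the descent. Theorem 1.5 is proved in Section 5.

**Standing Notations.** We assume $p\ge5$ and put $n=p-1$. The ring $\mathbb C[M]$ has the basis $x^m$ $(m\in M)$, with $\sigma x^m=x^{\sigma m}$. Its fraction field is $\mathbb C(M)$ and its spectrum is the torus $T$. We write $\omega_M$ for the wedge product of the forms $d\log x^m$ over a basis of $M$.

A *place* of a function field over $\mathbb C$ is a divisorial valuation with value group $\mathbb Z$. For a place $\xi$:

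- $i(\xi)\in\{1,p\}$ is the order of its inertia group in $\pi$;
- $A_\omega(\xi)=1+\operatorname{ord}_\xi\omega$, for a non-zero differential form $\omega$ of top degree;
- $\xi(H)$ is the minimum of $\xi$ on a finite set or finite-dimensional space $H$ of functions.

Valuations are extended linearly to rational powers of functions. A wedge product of forms $d\log f$ always has $A_\omega\ge0$.

For a place $w$ of $\mathbb C(M)$, put $A(w)=A_{\omega_M}(w)$, and define $\bar w\in N$ by $\langle m,\bar w\rangle=w(x^m)$. The monomial valuation attached to a primitive $v\in N$ is also called $v$, and $A(v)=0$. If $\bar w=0$, then $w$ is centred on $T$. In that case $A(w)=1$ when $w$ is a prime divisor of $T$, and $A(w)\ge2$ otherwise.

## §2. Generalities

The representation $M_{\mathbb Q}$ is irreducible and non-trivial. The lattices $(\sigma-1)M$ and $M^+=(\sigma-1)^{-1}M$ are isomorphic to $M$, and the first is the only $\pi$-stable sublattice of index $p$. Put $N^+=(\sigma-1)^{-1}N$.

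Every extension $1\to\mathbb C^*\to U\to M\to1$ of $\pi$-modules splits, because $\sigma-1$ is surjective on the torus $\operatorname{Hom}(M,\mathbb C^*)$.

For a bounded set $S\subset M_{\mathbb R}$, define
$$\operatorname{diam}S=\inf_{0\ne v\in N}\ \sup_{m,m'\in S}\|m-m'\|_v .$$
If $\operatorname{diam}S<b(M)$, then $(S-S)\cap M\subset\{0\}$.

For a $\pi$-stable rational polytope $Q$, define
$$h_Q(v)=\max_{m\in Q}\langle -m,v\rangle,\qquad \lambda(Q)=\min_{0\ne v\in N^+}h_Q(v).$$
If $Q\ne\{0\}$, then $0$ is an interior point of $Q$, and $\lambda(Q)>0$.

**Lemma 2.1.** *There is a non-zero $v\in N$ such that $\|m\|_v\le4\lambda(Q)$ for all $m\in Q$. In particular, $\operatorname{diam}Q\le8\lambda(Q)$.*

*Proof.* Choose $0\ne v'\in N^+$ with $h_Q(v')=\lambda(Q)$. For $m\in Q$, the numbers $\langle gm,v'\rangle$ are at least $-\lambda(Q)$, and their sum over $g$ is $0$. Hence $\|m\|_{v'}\le2\lambda(Q)$. Take $v=(\sigma-1)v'$. ∎

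**Lemma 2.2** (Noether–Fano inequality). *Let $\pi$ act faithfully on a function field $F$, and suppose that $F^\pi=L(z_1,z_2)$ with $z_1,z_2$ algebraically independent over $L$. Let $1=l_0,\dots,l_r$ generate $L$ over $\mathbb C$. Let $H$ be the $\mathbb C$-span of all $l_j$, $l_jz_1$, $l_jz_2$.*

*Then for every non-zero top form $\omega$, every $u\in F^*\otimes\mathbb Q$ and every $0<c<3$, there is a place $\xi$ with*
$$A_\omega(\xi)+\xi(u)-c\,\xi(H)<i(\xi).$$

*Proof.* After changing $u$ we may take $\omega=\omega_L\wedge dz_1\wedge dz_2$, where $\omega_L$ is a top form of $L$. Let $Z$ be the normalization of $\mathbb P^2_L$ in $F$, and let $\xi$ be a prime divisor of $Z$.

If $\xi$ does not lie over the line at infinity, then $A_\omega(\xi)=i(\xi)$ and $\xi(H)=0$. If it does, then $A_\omega(\xi)=-2i(\xi)$ and $\xi(H)=-i(\xi)$.

Suppose the lemma fails. Then $\xi(u)\ge0$ in the first case, and $\xi(u)\ge(3-c)i(\xi)>0$ in the second. So a power of $u$ has a zero but no pole on the projective variety $Z$, which is impossible. ∎

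In the next lemma $F_0$ is $\mathbb C$ or $\mathbb C(t)$, and $\xi$ is a place of $F_0(M)$. Define $A'(\xi)$ as follows.

- If $F_0=\mathbb C$, put $A'(\xi)=A(\xi)$.
- If $F_0=\mathbb C(t)$, put $A'(\xi)=A_{\omega_M\wedge d\log s}(\xi)$. Here $s$ is a coordinate of $\mathbb P^1$ vanishing at the centre of $\xi|_{F_0}$, or any coordinate if $\xi$ is trivial on $F_0$.

For $f=\sum a_mx^m\in F_0[M]$, put $\xi^\flat(f)=\min_m\xi(a_mx^m)$.

**Lemma 2.3.** *Let $0\ne f\in F_0[M]$ have its exponents in a polytope $\Delta$. Let $c>0$ satisfy $c(\Delta-\Delta)\cap M=\{0\}$. Then*
$$c\,\bigl(\xi(f)-\xi^\flat(f)\bigr)\le A'(\xi).$$

*Proof.* Consider the exponents $m$ at which $\xi(a_mx^m)$ is minimal, and choose a vertex of their convex hull. Divide $f$ by the corresponding term. Now $0\in\Delta$, $a_0=1$ and $\xi^\flat(f)=0$.

Let $\omega$ be the logarithmic form that defines $A'$. Realize $\xi$ as a prime divisor on a smooth variety. Spread out all the data over a finitely generated ring, and reduce modulo a general maximal ideal. The orders along $\xi$ of $\omega$, $f$, $s$, the $a_m$ and the $x^m$ are unchanged. So we may work over an algebraically closed field of positive characteristic.

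Let $r$ be a power of the characteristic, and let $\mathcal C$ be the corresponding iterate of the Cartier operator on top forms. In coordinates $y_j$, it sends $y^\alpha\bigwedge d\log y_j$ to $y^{\alpha/r}\bigwedge d\log y_j$ if $r$ divides $\alpha$, and to $0$ otherwise. Using local coordinates at a general point of $\xi$, we get
$$A_{\mathcal C\eta}(\xi)\ge A_\eta(\xi)/r\qquad\text{whenever }\mathcal C\eta\ne0.\tag{1}$$

Put $k=\lfloor cr\rfloor$. The exponents of $f^k$ lie in $k\Delta$, so the only one that can lie in $rM$ is $0$. By the choice of the vertex, the coefficient of $x^0$ in $f^k$ is $1$ plus a sum of terms of positive value. If $\xi$ is trivial on $F_0$, there are no such terms. Otherwise the coefficient is a rational function of $s$ with value $1$ at $s=0$.

In both cases $\mathcal C(f^k\omega)=f'\omega$ with $\xi(f')=0$. So (1) gives $rA'(\xi)\ge k\,\xi(f)+A'(\xi)$. Divide by $r$ and let $r\to\infty$. ∎

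**Lemma 2.4.** *Let $\pi$ act on a function field $F$ of transcendence degree $n$ or $n+1$. Let $M_0\subset F^*$ be a $\pi$-submodule isomorphic to a non-zero ideal of $\mathbb Z[\zeta_p]$. Let $\omega$ be $\omega_{M_0}$ or $\omega_{M_0}\wedge d\log s$ respectively, where $s\in F^*$, and assume $\omega\neq0$. If $i(\xi)=p$, then $A_\omega(\xi)\ge2p$.*

*Proof.* The place $\xi$ is $\pi$-invariant, so it vanishes on $M_0$. The group $\pi$ acts trivially on the residue field, so every element of $(\sigma-1)M_0$ has residue $1$. Take such an element $z\ne1$. Then $\xi$ is centred at the identity of the torus whose character lattice is generated by the conjugates of $z$.

The functions $u_j=\sum_k\zeta_p^{-jk}\sigma^k(z)$, for $1\le j\le n$, are local coordinates at this point. Hence $\omega_{M_0}$ is a unit times $\prod u_j\cdot\bigwedge d\log u_j$, and $A_\omega(\xi)\ge\sum\xi(u_j)$.

Let $\theta$ be the eigenvalue of $\sigma$ on $\mathfrak m_\xi/\mathfrak m_\xi^2$. Since $\sigma u_j=\zeta_p^ju_j$, we have $\theta^{\xi(u_j)}=\zeta_p^j$. So the positive integers $\xi(u_j)$ are distinct, and their sum is at least $p(p-1)/2\ge2p$. ∎

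## §3. Proof of Theorem 1.6: from rulings to gradings

In Sections 3 and 4 we assume $b(M)>512$ and put $F=\mathbb C(M)(y)$. We suppose, for a contradiction, that $F^\pi=L(z_1,z_2)$, and we fix $H$ as in Lemma 2.2. The space $H$ contains $1$, is fixed elementwise by $\pi$, and generates $F^\pi$.

A **ruling** of $F$ is a $\pi$-equivariant identification $F=K(y)$, where $K=\mathbb C(M)$ and $\sigma y=y$. Its **degree** is the degree of $H$ on $\mathbb P^1_K$, namely
$$e=-\sum_\xi\deg(\xi)\,\xi(H),$$
the sum being over the closed points of $\mathbb P^1_K$. This is a positive integer. By definition, $F$ has at least one ruling.

A **grading** of $F$ is a subring $R=\bigoplus_{m\in M}R_m$ with fraction field $F$ such that

- $R_0=F_0$ is a field $\mathbb C(t)$;
- each $R_m$ has dimension one over $F_0$;
- $\sigma R_m=R_{\sigma m}$.

Such a ring is isomorphic to $F_0[M]$, so it is factorial. Write $H=uH'$, where $H'\subset R$ has no common factor. The **Newton polytope** of the grading is the convex hull of the degrees that occur in $H'$. It is well defined up to translation.

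**Proposition 3.1.** *If $F$ has a ruling of degree $e$, then it has a grading whose Newton polytope has diameter at most $128e$.*

*Proof.* Put $c=2/e$, $K_0=K^\pi$ and $K_\infty=\mathbb C(M_{\mathbb Q})\subset\bar K$. Let $B=KY_1\oplus KY_2$, where $y=Y_2/Y_1$ and $\sigma Y_i=Y_i$. The space $H$ is proportional to the span of a tuple $\mathbf f=(f_j)$ of binary forms of degree $e$ over $K_0$ with no common zero. Put $\delta=Y_1\wedge Y_2$.

**Step 1. Norms.**

A *norm* $\nu$ over a place $w$ of $K$ is given by an extension of $w$ to $\bar K$ and a basis $X_1,X_2$ of $B\otimes\bar K$. The value $\nu(f)$ of a form $f$ is the least value of its coefficients in this basis, and $\nu(aX_1\wedge X_2)=w(a)$. Put
$$\chi(\nu)=\nu(\mathbf f)-\tfrac e2\,\nu(\delta).$$
Multiplying $X_1$ and $X_2$ by a common scalar does not change $\chi$. Up to such a rescaling, every norm is given by a basis $\bigl(Y_1,(Y_2-aY_1)/a'\bigr)$.

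A norm restricts on $F$ to $\xi/\kappa$, where $\xi$ is a place and $\xi|_K=\kappa w$. Conversely, let $\xi$ be a place of $F$ that is non-trivial on $K$. Its restriction to $K$ is divisorial and its residue extension is transcendental. So $\xi$ extends to a Gauss valuation of $\bar K(y)$, and hence comes from a norm.

For the basis above, with $\rho=w(a')$, we have
$$\nu(Y_1)=0,\qquad \nu(\delta)=\rho,\qquad A_{\omega_M\wedge dy}(\xi)=\kappa\bigl(A(w)+\rho\bigr).\tag{2}$$
To see the last formula, adjoin $a$ and $a'$ to $K$ and use the coordinate $(y-a)/a'$. In characteristic $0$, passing to a finite extension multiplies $A_\omega$ by the ramification index.

Choose $d$ so that the $SL_2$-invariants of degree $d$ cut out the null cone in the space of such tuples. Let $\mathcal J$ be the $\mathbb C$-span of their values at $\mathbf f$, computed in a basis with $X_1\wedge X_2=\delta$. We claim that
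$$\max_{\nu\text{ over }w}\chi(\nu)=w(\mathcal J)/d.\tag{3}$$

The inequality $\le$ is immediate. For the other, recall that the norms up to rescaling are the rational points of a metric tree. On the subtree spanned by the zeros of the $f_j$, the function $\chi$ is piecewise linear with finitely many breaks, all rational. It decreases as one leaves this subtree. It tends to $-\infty$ along the ends of the subtree, because the $f_j$ have no common zero. So $\chi$ has a maximum.

At a maximum, the reduction of $\mathbf f$ has no common zero of multiplicity greater than $e/2$, since moving towards such a zero would increase $\chi$. By the Hilbert–Mumford criterion [MFK, Theorem 2.1], this reduction is not in the null cone. This proves (3). We call the maximizing norms *optimal*.

**Step 2. Normalization along $T$.**

Let $w$ be a prime divisor of $T$. It is unramified over $K_0$, by Lemma 2.4. Among the norms over $w$ given by bases defined over $K_0$, choose one, $\nu_w$, with $\chi$ maximal. We choose these equivariantly in $w$, and we use the basis $(Y_1,Y_2)$ for almost all $w$.

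We claim that
$$\chi(\nu)\le\chi(\nu_w)\quad\text{for every norm $\nu$ over $w$ with }\kappa=1.\tag{4}$$
Choose $a\in K_0$ with $\xi(y-a)$ maximal, and $a'\in K_0$ with $w(a')=\xi(y-a)$. Let $\nu_0$ be the norm given by $Y_1$ and $X_2=(Y_2-aY_1)/a'$. If $\nu=\nu_0$ up to rescaling, we are done.

Otherwise $\nu$ is given by $Y_1$ and $(X_2-a_1Y_1)/a_2$, where $w(a_1)=0$ and $w(a_2)>0$. By the choice of $a$, the residue of $a_1$ does not lie in the residue field of $K_0$. Take $f_j$ with $\nu_0(f_j)=\nu_0(\mathbf f)$. The residue of $a_1$ has a distinct conjugate, so its multiplicity as a zero of the reduction of $f_j$ is at most $e/2$. Therefore
$$\nu(f_j)\le\nu_0(f_j)+\tfrac e2w(a_2),\qquad \nu(\delta)=\nu_0(\delta)+w(a_2).$$
Thus $\chi(\nu)\le\chi(\nu_0)$, and (4) follows.

Since $\mathbb C[M]$ is factorial, there are $\alpha,\beta\in K^*$ with $\nu_w(\alpha\mathbf f)=\nu_w(\beta\delta)=0$ for all prime divisors $w$ of $T$. The ratios $\sigma\alpha/\alpha$ and $\sigma\beta/\beta$ are units. After multiplying $\alpha$ and $\beta$ by monomials with exponents in $M_{\mathbb Q}$, we may assume that both are eigenvectors of $\sigma$.

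From now on replace $\mathbf f$ by $\alpha\mathbf f$ and $\delta$ by $\beta\delta$, and redefine $\chi$ and $\mathcal J$ accordingly. Statements (3) and (4) remain true, and now $\chi(\nu_w)=0$. By (3), $\mathcal J\subset x^m\mathbb C[M]$ for some $m\in M_{\mathbb Q}$.

Let $P$ be $1/d$ times the Newton polytope of $\mathcal J$. It is $\pi$-stable. For a primitive $v\in N$, the optimal norms over $v$ have $\chi=-h_P(v)$.

**Step 3. We prove that $\lambda(cP)<1$.**

For a place $\xi$ of $F$ put
$$E(\xi)=A_{\omega_M\wedge dy}(\xi)+\xi(\beta)-c\,\xi(\mathbf f/Y_1^e).$$
If $\xi$ is trivial on $K$, then $E(\xi)=1=i(\xi)$. Otherwise (2) gives $E(\xi)=\kappa\bigl(A(w)-c\chi(\nu)\bigr)$.

Suppose that $\lambda(cP)\ge1$. Choose $0<\tau\le1$ with $\lambda(\tau cP)=1$. Choose $0\ne J\in\mathcal J$ and put $u=J^{(1-\tau)c/d}$. By Lemma 2.1, $\operatorname{diam}(2\tau cP)\le16$. So Lemma 2.3 applies to the elements of $\mathcal J$ with the constant $2\tau c/d$. Together with (3), it gives
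$$E(\xi)+\xi(u)\ \ge\ \kappa\bigl(A(w)-\tau c\chi(\nu)\bigr)\ \ge\ \kappa\bigl(\tfrac12A(w)+h_{\tau cP}(\bar w)\bigr).$$

The right side is at least $1$ if $\bar w\ne0$, if $A(w)\ge2$, or if $\kappa\ge2$. In the remaining case $w$ is a prime divisor of $T$ and $\kappa=1$, and then the middle term is at least $1$ by (4). If $i(\xi)=p$, then $i(w)=p$, and the right side is at least $p$ by Lemma 2.4.

Thus $E(\xi)+\xi(u)\ge i(\xi)$ for every place $\xi$. Since $c\le2$, this contradicts Lemma 2.2.

We may therefore fix a $\pi$-stable rational polytope $Q$ with $\lambda(Q)=1$ that contains $cP$ in its interior. Put $h=h_Q$. By Lemma 2.1, we may also fix $0\neq v_0\in N$ such that $\|\cdot\|=\|\cdot\|_{v_0}$ is at most $4$ on $Q$.

From now on, optimal norms over a primitive $v\in N$ are scaled so that $\nu(\mathbf f)=0$. They then satisfy
$$\nu(\delta)=h_{cP}(v)\le h(v).\tag{5}$$

**Step 4. Small linear forms.**

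Let $\mathcal S$ be the set of elements $s=x^mg$, with $m\in M_{\mathbb Q}$ and $0\ne g\in B$, such that

- (a) $\nu_w(s)\ge0$ for every prime divisor $w$ of $T$;
- (b) $\nu(s)\ge-h(v)$ for every primitive $v\in N$ and every optimal $\nu$ over $v$.

This set is $\pi$-stable. We claim that it spans $B\otimes K_\infty$.

Fix a smooth projective toric compactification of $T$, and a very ample toric divisor on it with polytope $Q_0$. Choose $j$ so large and divisible that $K_j=\mathbb C(\frac1jM)$ contains $\alpha$ and $\beta$, and that $cP+\frac njQ_0\subset Q$. Let $X$ be the toric variety with the same fan and with function field $K_j$. Let $\Theta$ be its very ample divisor with polytope $\frac1jQ_0$.

Choose a smooth projective model $W$ of $K_j(y)$, equivariant under $\Gamma=\operatorname{Gal}(K_j/K)$, with a morphism $\psi:W\to X$. We also require that the system $\mathbf f/Y_1^e$ be resolved on $W$, and that
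$$D=-\tfrac3e\sum_\xi\xi(\mathbf f/Y_1^e)\,[\xi]$$
have simple normal crossing support. Here $\xi$ runs over the prime divisors of $W$. The divisor $D$ is nef and big, because $H$ generates a subfield of finite index.

Put $K_W=\operatorname{div}(\beta\,\omega_M\wedge dy)$ and $\mathcal F=\psi_*\mathcal O(K_W+\lceil D\rceil)$. The global and relative Kawamata–Viehweg vanishing theorems [La, §9.1] give $H^i(X,\mathcal F(k\Theta))=0$ for $i>0$ and $k\ge0$. By Castelnuovo–Mumford regularity [La, §1.8], $\mathcal F(n\Theta)$ is globally generated.

The generic fibre of $\mathcal F$ consists of the polynomials in $y$ of degree at most one, so it is $Y_1^{-1}(B\otimes K_j)$. The space of global sections of $\mathcal F(n\Theta)$ is $\Gamma$-stable. Hence it is spanned by eigenvectors $s/Y_1$, with $s=x^mg$ and $g\in B$.

The pair $(W,\lceil D\rceil-D)$ is klt. So for such an $s$ and every place $\xi$ of $K_j(y)$,
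$$\xi(s/Y_1)+A_{\beta\omega_M\wedge dy}(\xi)-\tfrac3e\,\xi(\mathbf f/Y_1^e)+n\,\xi(\psi^*\Theta)>0 .$$
By (2), for every norm $\nu$ over a place $w$ of $K_j$ this reads
$$\nu(s)+A(w)+\nu(\delta)-\tfrac3e\,\nu(\mathbf f)+n\,w(\Theta)>0.$$
The left side does not change when $\nu$ is rescaled.

Apply this to $\nu_w$, noting that $K_j/K$ is unramified along $T$. We get $\nu_w(g)>-1$. Since $\nu_w(g)$ is an integer, (a) holds. Apply it next to an optimal norm over $v$. We get $\nu(s)>-h_{cP}(v)-\frac njh_{Q_0}(v)\ge-h(v)$, which is (b). The claim is proved.

**Step 5. The determinant is a monomial.**

Let $s_1,s_2\in\mathcal S$ be linearly independent, and write $s_1\wedge s_2=\vartheta\delta$. By (a), $\vartheta\in x^m\mathbb C[M]$ for some $m\in M_{\mathbb Q}$. By (b) and (5), $v(\vartheta)\ge-3h(v)$ for all $v$. So the exponents of $\vartheta$ lie in $3Q$, which has diameter at most $24<b(M)$. Therefore
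$$s_1\wedge s_2\in\mathbb C^*x^\gamma\delta\quad\text{for some }\gamma\in3Q.\tag{6}$$

Fix such a pair, and write $f_j=\sum_k a_{jk}s_1^{e-k}s_2^k$. By (a) and (6), the basis $(s_1,s_2)$ defines the norm $\nu_w$ for every prime divisor $w$ of $T$. Hence $a_{jk}\in\mathbb C[M_{\mathbb Q}]$.

Let $(X_1,X_2)$ be a basis defining an optimal norm over $v$. The coordinates of $X_i$ in the basis $(s_1,s_2)$ are $\pm(X_i\wedge s_k)/(s_1\wedge s_2)$. By (b), (5) and (6), their values are at least $-2h(v)-\langle\gamma,v\rangle$. Since $\nu(\mathbf f)=0$, it follows that
$$\text{the exponents of every }a_{jk}\text{ lie in }2eQ-e\gamma.\tag{7}$$

**Step 6. The action of $\pi$.**

Write $s_i=x^{m_i}g_i$, and put $y_1=g_2/g_1\in F$. Then $F=K(y_1)$. We will find $\rho\in M_{\mathbb Q}$ with $\|\rho\|\le48$ such that $\sigma$ preserves $\mathbb C(y_2)$, where $y_2=x^{-\rho}s_2/s_1$.

For $g\in\pi$ we have $gs_i\in\mathcal S$. By Cramer's rule and (6),
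$$gs_i=\sum_{k=1}^2c_{ik}\,x^{\gamma_{ik}}s_k,\qquad c_{ik}\in\mathbb C,\quad\|\gamma_{ik}\|\le24 .$$

*Case 1. For all $g$ and $i$, only one of $c_{i1},c_{i2}$ is non-zero.*

Then $\pi$ permutes the two lines spanned by $s_1$ and $s_2$. Since $p$ is odd, it preserves each of them. So $g(s_2/s_1)\in\mathbb C^*x^{\gamma(g)}s_2/s_1$, where $\gamma(g)$ is a cocycle with $\|\gamma(g)\|\le48$. Let $-\rho$ be the average of the $\gamma(g)$. Then $\gamma(g)=g\rho-\rho$, and $\sigma y_2\in\mathbb C^*y_2$.

*Case 2. For some $g$ and $i$, both $c_{i1}$ and $c_{i2}$ are non-zero.*

The space $B\otimes K_\infty$ is the direct sum of the subspaces $x^mB$, for $m\in M_{\mathbb Q}/M$. Hence $m_1+\gamma_{i1}\equiv m_2+\gamma_{i2}\pmod M$. Put $\rho=\gamma_{i1}-\gamma_{i2}$. Then $s_1$ and $x^{-\rho}s_2$ both lie in $x^{m_1}B$, and $y_2\in F$.

Consider the matrix of $\sigma$ in the basis $(s_1,x^{-\rho}s_2)$. Its non-zero entries are constants times monomials. Their exponents have norm at most $120$, and they are all congruent to $\sigma m_1-m_1$ modulo $M$. Since $240<b(M)$, these exponents are equal. So $\sigma y_2$ is a fractional linear function of $y_2$ with constant coefficients.

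In both cases $y_2=x^{m_0}y_1$ for some $m_0\in M_{\mathbb Q}$. There are two possibilities.

- If $m_0\in M$, put $R=\mathbb C(y_2)[M]$.
- If $m_0\notin M$, we are in Case 1. Then $\sigma y_1\in F$ gives $(\sigma-1)m_0\in M$, so $M+\mathbb Zm_0=M^+$. Put $R=\mathbb C(y_2^p)[M][y_1^{\pm1}]$, with $\deg y_1=-m_0$.

In each case $R$ is a grading of $F$, by $M$ or by $M^+\cong M$.

The space $H$ is proportional to the span of the elements
$$f_j/s_1^e=\sum_ka_{jk}\,x^{k\rho}\,y_2^k .$$
After multiplication by a common monomial, these lie in $R$. By (7), their degrees lie in a translate of $2eQ+[0,e]\rho$. This set has diameter at most $16e+48e=64e$ for the norm $\|\cdot\|$. Removing a common factor only shrinks the Newton polytope, up to translation.

Finally, $(\sigma-1)v_0$ lies in the dual lattices of both $M$ and $M^+$, and $\|\cdot\|_{(\sigma-1)v_0}\le2\|\cdot\|$. So the Newton polytope of the grading has diameter at most $128e$. ∎

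## §4. Proof of Theorem 1.6: from gradings to rulings

**Proposition 4.1.** *Let $e$ be a positive integer. If $F$ has a grading whose Newton polytope has diameter at most $128e$, then it has a ruling of degree less than $e$.*

*Proof.* Let $U$ be the group of non-zero homogeneous elements of $R$, which is also the unit group of $R$. Choose a multiplicative family $x^m\in R_m$. It need not be equivariant, but the form $\omega=\omega_M\wedge dt$ does not depend on the choice.

**Step 1. Local functions.**

Write $H=uH'$ as in Section 3. Then $\sigma u/u\in U$, so
$$u_0=\Bigl(\prod_{g\in\pi}\frac{gu}{u}\Bigr)^{1/p}$$
is an element of $U\otimes\mathbb Q$. For a valuation $\xi$ of $F$ put
$$\varphi(\xi)=\xi(u_0)-\xi(H')=\tfrac1p\,\xi\Bigl(\prod_g gu\Bigr)-\xi(H).$$
The second expression shows that $\varphi$ is $\pi$-invariant.

Let $Z$ be the finite set of elements $z/u_0$, where $z$ runs over the non-zero homogeneous components of a basis of $H'$. Let $\Delta$ be the convex hull of their degrees. It is a translate of the Newton polytope. It is not a point, because $H\not\subset F_0$.

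Every homomorphism $\nu:U\to\mathbb Q$ that restricts to a valuation on $F_0$ extends to a Gauss valuation of $F$, and
$$\varphi(\nu)=\max_{z\in Z}\bigl(-\nu(z)\bigr).$$
If $\nu$ is trivial on $F_0$, it is an element $v\in N_{\mathbb Q}$, and $\varphi(v)=h_\Delta(v)$. In particular $\Delta$ is $\pi$-stable. Put
$$\lambda=\lambda(\Delta),\qquad c=\max(6/\lambda,\ 2/e).$$
By Lemma 2.1 and the hypothesis, $\operatorname{diam}(2c\Delta)\le512<b(M)$. Since $\Delta-\Delta$ contains a non-zero point of $M$, this forces $2c<1$.

For $q\in\mathbb P^1$, let $\mathcal V_q$ be the set of homomorphisms $\nu:U\to\mathbb Q$ extending $\operatorname{ord}_q$. It is an affine space under $N_{\mathbb Q}$, on which $\varphi$ is convex, piecewise linear and proper. Put $\varepsilon(\nu)=[\nu(U):\mathbb Z]$, and call $\nu$ *integral* if $\varepsilon(\nu)=1$. Define
$$d_q=\min_{\nu\in\mathcal V_q}\Bigl(1-\frac1{\varepsilon(\nu)}+c\,\varphi(\nu)\Bigr).$$
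The minimum exists. Indeed, comparison with a point that minimizes $\varphi$ leaves only finitely many $\nu$ to consider.

For almost all $q$, there is an integral point of $\mathcal V_q$ that vanishes on $Z$ and on all $x^m$. It is the unique minimizer of $\varphi$, and $d_q=0$.

**Step 2. We prove that $\sum_qd_q<2$.**

Suppose not. Choose rational numbers $d'_q\le d_q$, almost all zero, with sum $2$. Choose $a\in F_0^*\otimes\mathbb Q$ with $\operatorname{ord}_q(a\,dt)=-d'_q$ for all $q$. For a place $\xi$ of $F$ put
$$E(\xi)=A_\omega(\xi)+\xi(a)+c\,\varphi(\xi).$$
Write $\xi|_{F_0}=\kappa\operatorname{ord}_q$ with $\kappa\ge0$. Lemma 2.3, with the constant $2c$, gives
$$E(\xi)\ge\tfrac12A'(\xi)+\kappa(1-d'_q)+c\,\varphi(\xi^\flat).$$
There are three possibilities.

- If $\kappa>0$, then $\xi^\flat=\kappa\nu$ with $\nu\in\mathcal V_q$. The last two terms add up to at least $\kappa/\varepsilon(\nu)\ge1$.
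- If $\kappa=0$ and $\xi^\flat$ is a non-zero $v\in N$, the last term is at least $c\lambda\ge6$.
- If $\xi$ vanishes on $U$, it is centred on $\operatorname{Spec}R$. Either $A'(\xi)\ge2$, or $\xi$ is a prime divisor of $\operatorname{Spec}R$. In the latter case $\xi(H')=0$ and $E(\xi)=1$.

So $E(\xi)\ge1$ in all cases.

Now suppose that $i(\xi)=p$. Take $z\in U$ of non-zero degree, and let $M_0$ be generated by the conjugates of $\sigma z/z$. It embeds in $M$ with finite index. So $\omega_{M_0}\wedge d\log s$ is a non-zero constant times $\omega_M\wedge d\log s$. Lemma 2.4 gives $A'(\xi)\ge2p$, and hence $E(\xi)\ge p$.

Thus $E(\xi)\ge i(\xi)$ for all $\xi$, which contradicts Lemma 2.2.

**Step 3. A point $\nu_q\in\mathcal V_q$ for each $q$.**

*If $q$ is not fixed by $\pi$,* choose $\nu_q$ equivariantly, minimizing $\varphi$ among the integral points.

We claim that $d_q=c\varphi(\nu_q)$. Since $0\in\Delta$, some convex combination $z_0$ of the elements of $Z$ lies in $F_0^*\otimes\mathbb Q$. For every $q'$ we have $\varphi\ge-\operatorname{ord}_{q'}z_0$ on $\mathcal V_{q'}$, and these lower bounds add up to $0$. Suppose $d_q$ were attained at a non-integral point. The same would then hold at all $p$ points in the orbit of $q$, and we would get $\sum d_{q'}\ge p/2>2$. This proves the claim.

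*If $q$ is fixed by $\pi$,* let $\nu_q$ be the unique fixed point of $\mathcal V_q$. By convexity it minimizes $\varphi$. It differs from any integral point by an element of $N^+$, so $\varepsilon(\nu_q)$ is $1$ or $p$. In the first case $d_q=c\varphi(\nu_q)$. In the second case we call $q$ *special*; then $d_q\ge c\varphi(\nu_q)$.

The sum $\sum_q\nu_q$ is finite on each element of $U$. It vanishes on $F_0^*$ and is $\pi$-invariant. Therefore
$$\sum_q\nu_q=0.\tag{8}$$

Put $\eta=\sum_q\varphi(\nu_q)$. Then $c\eta<2$ by Step 2. For $z\in Z$, (8) gives
$$-\nu_q(z)=\sum_{q'\ne q}\nu_{q'}(z)\ge\varphi(\nu_q)-\eta .$$
Hence $\eta\ge0$, and for all $v\in N_{\mathbb Q}$,
$$\varphi(\nu_q+v)\ge\varphi(\nu_q)+h_\Delta(v)-\eta.\tag{9}$$

Let $q$ be special, and let $\nu=\nu_q+v$ with $v\ne0$. Put $\varepsilon=\varepsilon(\nu)$. Then $0\ne\varepsilon v\in N^+$, so $c\,h_\Delta(v)\ge6/\varepsilon$. By (9) and the minimality of $\varphi(\nu_q)$,
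$$-\frac1\varepsilon+c\varphi(\nu)-c\varphi(\nu_q)\ \ge\ -\frac1\varepsilon+\max\Bigl(0,\frac6\varepsilon-c\eta\Bigr)\ \ge\ -\frac{c\eta}6 .$$
Taking the point $\nu_q$ itself into account, we get $d_q\ge c\varphi(\nu_q)+1-\max(1/p,\ c\eta/6)$. If $k$ is the number of special points, then
$$2>c\eta+k\bigl(1-\max(1/p,\ c\eta/6)\bigr).$$
The maximum is less than $1/3$, so $k\le2$. By (8), $k\ne1$. If $k=2$, the inequality says that $c\eta<\max(2/p,\ c\eta/3)$, so $c\eta<2/p$. In summary,
$$\text{either }k=0\text{ and }\eta<2/c,\qquad\text{or }k=2\text{ and }p\,\eta<2/c.\tag{10}$$

**Step 4. The new ruling.**

Let $U'$ be the group of $z\in U$ with $\nu_q(z)=0$ for all $q$. Every divisor of degree $0$ on $\mathbb P^1$ is principal. So, by (8), the degree map identifies $U'/\mathbb C^*$ with
$$M'=\{m\in M:\ \nu_q(x^m)\in\mathbb Z\text{ for all }q\}.$$
Let $K'$ be the field generated by $U'$.

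If $k=0$, then $M'=M$ and $F=K'(t)$.

If $k=2$, choose $t$ so that the special points are $0$ and $\infty$. By (8), $M'$ has index $p$ in $M$, so $M'=(\sigma-1)M$. There is $z\in U$ with $\nu_0(z)=1/p$, $\nu_\infty(z)=-1/p$, and $\nu_q(z)=0$ for all other $q$. Then $z^p/t\in U'$ and $F=K'(z)$.

In both cases $M'\cong M$, and the extension $U'$ of $M'$ by $\mathbb C^*$ splits. So $K'\cong\mathbb C(M)$ equivariantly. The extension $F^\pi/K'^\pi$ is the function field of a conic that splits over $K'$. Since $[K':K'^\pi]=p$ is odd, the conic is already split. So $F=K'(y')$ with $\sigma y'=y'$, and we have a ruling.

It remains to bound its degree $e'$. Let $\xi$ be a closed point of $\mathbb P^1_{K'}$. It vanishes on $U'$. If it is trivial on $F_0$, then it vanishes on $U$, and $\xi(H')\ge0$.

Otherwise $\xi|_{F_0}=\kappa_\xi\operatorname{ord}_q$ for some $q$. Then $\xi$ agrees with $\kappa_\xi\nu_q$ on $U$, and so $\xi(H')\ge\kappa_\xi\nu_q(H')$. For each $q$, the sum of $\kappa_\xi\deg\xi$ over these points is $[F:K'(t)]=[M:M']$.

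Using the product formula, (8) and (10), we obtain
$$e'\le-[M:M']\sum_q\nu_q(H')=[M:M']\,\eta<2/c\le e.\qquad∎$$

**Proof of Theorem 1.6.** Choose a ruling of $F$ of the least possible degree $e$. Propositions 3.1 and 4.1 produce a ruling of smaller degree. This is a contradiction. ∎

## §5. Proof of Theorem 1.5

**Lemma 5.1.** *If $p\ge512$, then at most $12000^p$ ideal classes $M$ of $\mathbb Z[\zeta_p]$ satisfy $b(M)\le512$.*

*Proof.* Suppose that $\|m\|_v\le512$ with $m,v\neq0$. The map
$$\theta:M\to\mathbb Z[\zeta_p],\qquad\theta(m')=\sum_{j=0}^{p-1}\langle\sigma^{-j}m',v\rangle\,\zeta_p^j$$
is $\mathbb Z[\zeta_p]$-linear. The coefficients of $\theta(m)$ add up to $0$ and are not all zero, so $\theta(m)\ne0$. Thus $M$ is isomorphic to an ideal that divides $\theta(m)$.

The absolute values of the coefficients of $\theta(m)$ add up to at most $512p$. So the number of possibilities for $\theta(m)$ is at most
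$$2^p\binom{513p}{p}\le3000^p .$$
The absolute norm of $\theta(m)$ is at most $(512p)^{p-1}\le p^{2p}$. Every non-zero prime ideal of $\mathbb Z[\zeta_p]$ has norm at least $p$. So $\theta(m)$ has at most $2p$ prime factors, counted with multiplicity, and at most $4^p$ ideal divisors. ∎

**Proof of Theorem 1.5.** A faithful irreducible representation $V$ of $G=G_{\ell,p}$ is induced from a non-trivial character of $C_\ell$. So $\mathbb C(V)=\mathbb C(x_0,\dots,x_{p-1})$, where $\sigma$ permutes the $x_j$ cyclically and a generator of $C_\ell$ acts by $x_j\mapsto\zeta_\ell^{\,r^j}x_j$. Here $r$ has order $p$ modulo $\ell$.

The group $G$ preserves the field $F_1=\mathbb C(x_1/x_0,\dots,x_{p-1}/x_0)$, and it multiplies $x_0$ by elements of $F_1$. By [AHK, Theorem 3.1], $\mathbb C(V)^G=F_1^G(y)$ for some $y$.

The field $F_1^{C_\ell}$ is generated by the monomials $\prod x_j^{a_j}$ with $\sum a_j=0$ and $\sum a_jr^j\equiv0\pmod\ell$. The map $(a_j)\mapsto\sum a_j\zeta_p^j$ identifies this $\pi$-lattice with $(1-\zeta_p)\mathfrak l$, where $\mathfrak l=(\ell,\zeta_p-r)$ is a prime above $\ell$. Therefore
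$$\mathbb C(V)^G\cong\mathbb C(\mathfrak l)^\pi(y).$$

Galois conjugate ideals have the same value of $b$. Let $\mathcal P_p$ be the set of primes $\ell\equiv1\pmod p$ with $b(\mathfrak l)>512$. For $\ell\in\mathcal P_p$, Theorem 1.6 shows that $\mathbb C(V)^G$ is not purely transcendental of degree $2$ over a subfield containing $\mathbb C$. In particular it is not rational.

Prime ideals of degree one are equidistributed among the ideal classes, and there are exactly $p-1$ of them above each $\ell\equiv1\pmod p$. By Lemma 5.1, for $p\ge512$ the complement of $\mathcal P_p$ therefore has relative density at most $12000^p/h_p$, where $h_p$ is the class number of $\mathbb Q(\zeta_p)$.

Finally, $h_p$ is at least the relative class number $h_p^-$, and $\log h_p^-\sim\frac14p\log p$ by [Wa, Theorem 4.20]. Hence $12000^p/h_p\le p^{-p/4+o(p)}$. ∎

When $\mathfrak l$ is principal, $\mathbb C(\mathfrak l)^\pi(y)$ is the fixed field of the regular representation of $\pi$, which is rational by Fischer's theorem. So for each large $p$, both answers occur among the quotients $V/G_{\ell,p}$, each for a set of primes $\ell$ of positive density.
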